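# ANALYTIC CURVES WHICH ARE NOT SET-THEORETIC COMPLETE INTERSECTIONS

Claude

*Autonomous unpublished manuscript*

## 1. The results.

We construct an irreducible complex curve in $\mathbf C^3$ which is not the common zero set of two entire functions, and similar curves in every Stein manifold of dimension at least three (theorems 1.1 and 1.2). This gives a negative answer to the holomorphic form of Kronecker's problem, which asks whether every space curve is the intersection of two surfaces. The obstruction is neither local nor topological. It comes from a lower bound for the multiplicity of the equations of a singular curve (theorem 1.3).

By a *curve* in a connected complex manifold $X$ of dimension $n$ we mean a closed analytic subset $Y$ of pure dimension one. It is a *set-theoretic complete intersection* in $X$ if
$$Y=\{z\in X: F_1(z)=\dots=F_{n-1}(z)=0\}\tag{1}$$
for some $F_1,\dots,F_{n-1}\in\mathcal O(X)$. No condition is imposed on their differentials. We say that $Y$ *supports a local complete intersection* if it is the zero set of a coherent sheaf of ideals which is locally generated by $n-1$ functions. This holds whenever $Y$ has the form (1) in some open neighborhood of $Y$.

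Forster and Ramspott proved that $n$ equations suffice for every analytic subset of an $n$-dimensional Stein manifold [FR1]. For $n\ge3$ they deduced from the Oka–Grauert principle that $n-1$ equations suffice for every curve which supports a local complete intersection, and in particular for every smooth curve [FR2]. Forstnerič [For] extended their homotopy principle, and he found submanifolds which are differentiable but not holomorphic complete intersections. His examples are accounted for by a topological invariant, the complex normal bundle.

In affine algebraic geometry the corresponding positive results are due to Storch [Sto] and Eisenbud and Evans [EE], and to Ferrand, Szpiro [Szp] and Mohan Kumar [MK]. Cowsik and Nori [CN] showed that $n-1$ equations suffice for all curves in affine $n$-space in positive characteristic. See [Fo], [Sch] and [Lyu] for surveys. We show that for analytic curves the bound $n$ cannot be lowered.

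**1.1 Theorem.** *Every Stein manifold $X$ of dimension $n\ge3$ contains an irreducible curve $Y$ which supports no local complete intersection. In particular, $Y$ is not the common zero set of $n-1$ holomorphic functions on $X$, or on any neighborhood of $Y$. If $X=\mathbf C^n$, we can take for $Y$ the image of a proper injective holomorphic map $\mathbf C\to\mathbf C^n$.*

The failure can be purely global.

**1.2 Theorem.** *For each $n\ge3$ there is a proper holomorphic immersion $\mathbf C\to\mathbf C^n$ whose image $Y$ has the following properties.*

*(a) Each point of $Y$ has a neighborhood in which $Y$ is a set-theoretic complete intersection.*

*(b) $Y$ is the zero set of a continuous map $\mathbf C^n\to\mathbf C^{n-1}$ which has degree one on the small spheres linking the regular part of $Y$.*

*(c) $Y$ is not a set-theoretic complete intersection in any open set containing it.*

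The curves in $\mathbf C^n$ given by theorem 1.1 also satisfy (b). The products $Y\times\mathbf C^r$ give irreducible analytic sets of any positive dimension and any codimension $d\ge2$ which are defined by $d$ equations locally, but not globally.

We use two kinds of singularities. In the following definition the expansions refer to some system of local holomorphic coordinates centered at the singular point.

**Definition 1.** A *generic $k$-fold point* is a curve germ with $k$ branches $\gamma_i(s)=c_is+O(s^2)$, where the $nk$ coordinates of $c_1,\dots,c_k\in\mathbf C^n$ are algebraically independent over $\mathbf Q$. A *generic cusp of order $k$* is the image of an injective holomorphic germ $\gamma(s)=\sum_{j\ge k}c_js^j$, where the $n(k+1)$ coordinates of $c_k,\dots,c_{2k}$ are algebraically independent over $\mathbf Q$.

**1.3 Theorem.** *Let $n\ge3$, and let $\Gamma\subset(\mathbf C^n,0)$ be a generic $k$-fold point or a generic cusp of order $k$. Put $C=3$ in the first case and $C=8$ in the second.*

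*(a) If $\Gamma=S\cap\{g=0\}$, where $S$ is an analytic germ of pure dimension two and $g$ is holomorphic, then $\operatorname{mult}_0S\ge k/C$.*

*(b) If $\Gamma$ is the zero set of a holomorphic germ $F:(\mathbf C^n,0)\to(\mathbf C^{n-1},0)$, and $m$ is the largest multiplicity of $F$ along a branch of $\Gamma$, then $m^{n-2}\ge k/C^{n-1}$.*

The multiplicity along a branch is recalled in section 2. For example, two surfaces in $\mathbf C^3$ which meet exactly in $k$ generic concurrent lines have intersection multiplicity at least $k/9$ along one of the lines. Along an irreducible curve the multiplicity of a system of equations is constant. Such a curve therefore cannot have the form (1) if it has generic singularities with unbounded $k$.

Theorem 1.3 also gives information on the classical problem for smooth projective curves.

**1.4 Corollary.** *Let $Z\subset\mathbf P^3$ be the rational curve parametrized by four polynomials of degree $k\ge3$ whose coefficients are algebraically independent over $\mathbf Q$. If $Z$ is the set-theoretic intersection of two surfaces, then both have degree at least $k/3$.*

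By comparison, a count of constants shows that $Z$ lies on surfaces of degree about $\sqrt{6k}$. For recent degree bounds in the case of rational quartics see [RQ].

The proof of theorem 1.3 differentiates the equations with respect to derivations of the field $\mathbf C$. A residue formula on $S$ then identifies two alternating forms. One is determined by $\Gamma$ and has rank at least $2k$. The other has rank bounded by a constant times $\operatorname{mult}_0S$. The idea of obstructing a rational equivalence by the rank of a two-form is due to Mumford [Mum]. The use of absolute differentials for this purpose comes from Bloch [Blo] and Green and Griffiths [GG]. The residue formula is a version of Parshin's reciprocity law [Par].

Our examples have infinitely many singular points. They do not decide Kronecker's problem for germs or for algebraic curves, and they do not concern the problems on smooth submanifolds posed in [For]. They suggest the following questions.

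*Problem 1.* Suppose that an irreducible curve in a Stein manifold is locally defined by $n-1$ equations which have one and the same multiplicity $m$ along all local branches. Is it a set-theoretic complete intersection?

*Problem 2.* What is the least $m$ such that $k$ generic concurrent lines in $\mathbf C^3$ are cut out by two equations with multiplicity $m$ along each line? Theorem 1.3 and lemma 4.2 give $k/9\le m\le(k-1)(k-2)$ for $k\ge3$.

Section 2 contains the facts on multiplicities, derivations and residues which we need. Theorem 1.3 and corollary 1.4 are proved in section 3, and theorems 1.1 and 1.2 in section 4.

## 2. Preliminaries.

We write $\mathcal O_n$ for the ring of convergent power series in $n$ variables. Branches of curves are always given by injective parametrizations.

Let $F=(F_1,\dots,F_{n-1})$ be holomorphic on an open set in $\mathbf C^n$, and suppose that $Y=F^{-1}(0)$ is a curve. At a regular point of $Y$, the restriction of $F$ to a transverse hypersurface has an isolated zero. The multiplicity of this zero is the *multiplicity of $F$ along $Y$* at that point. It depends only on the ideal generated by the $F_i$. It equals the degree of $F/|F|$ on a small linking sphere. Hence it is independent of the transversal and locally constant on the regular part of $Y$.

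Suppose that the branches of $Y$ at $0$ have multiplicities $k_i$, and that $F$ has multiplicity $m_i$ along the $i$-th branch. If the linear form $\ell$ vanishes on none of the tangent lines, then
$$\dim\mathcal O_n/(F_1,\dots,F_{n-1},\ell)=\sum_i m_ik_i.\tag{2}$$
This follows by counting the solutions of $F=0$, $\ell=\varepsilon$ with multiplicities.

The next result is Teissier's inequality for mixed multiplicities [Te2], applied to the ideal $(h_1,\dots,h_d)$ and the maximal ideal. We combine it with the description of mixed multiplicities by generic elements [Te1, chapter I].

**2.1 Theorem.** *Let $h_1,\dots,h_d\in\mathcal O_d$ vanish at $0$, and suppose that $\mu=\dim\mathcal O_d/(h_1,\dots,h_d)$ is finite. For generic linear combinations $g_1,\dots,g_{d-1}$ of the $h_i$ and a generic linear form $\ell'$,*
$$\dim\mathcal O_d/(g_1,\dots,g_{d-1},\ell')\le\mu^{(d-1)/d}.$$

We also need Puiseux's theorem with a parameter, which is a special case of the Abhyankar–Jung theorem [PR].

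**2.2 Theorem.** *If the discriminant of a Weierstrass polynomial over $\mathbf C[[x,v]]$ is a power of $x$ times a unit, then all its roots lie in $\mathbf C[[x^{1/E},v]]$ for some integer $E\ge1$.*

Let $\mathcal D$ be the complex vector space of all derivations of the field $\mathbf C$. No continuity is assumed. We use two standard facts.

- A derivation in $\mathcal D$ can be prescribed arbitrarily on a set which is algebraically independent over $\mathbf Q$.
- In characteristic zero, a derivation of a field extends uniquely to every algebraic extension.

Each $D\in\mathcal D$ acts coefficientwise on formal power series and Laurent series. The *rank* of an alternating form on $\mathcal D$ is the supremum of the ranks of its restrictions to finite dimensional subspaces.

For the residue formula put
$$P=\mathbf C[[t,x]],\qquad Q=\operatorname{Frac}P,\qquad K=\mathbf C((t)).$$
By Weierstrass preparation, $P[1/t]$ is a principal ideal domain. Its maximal ideals are generated by the irreducible Weierstrass polynomials $W\in\mathbf C[[t]][x]$. By Weierstrass division,
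$$P[1/t]/(W^N)=K[x]/(W^N)\qquad(N\ge1).\tag{3}$$

Let $L$ be a finite extension of $Q$, and let $A$ be the integral closure of $P[1/t]$ in $L$. It is a Dedekind domain. The completion of $L$ at a maximal ideal $\mathfrak p$ of $A$ has the form $\kappa((\pi))$, where $\kappa$ is a finite extension of $K$. For $h\in L$ set
$$\operatorname{res}_{\mathfrak p}(h\,dx)=\operatorname{Tr}_{\kappa/K}\Big([\pi^{-1}]\,h\,\frac{\partial x}{\partial\pi}\Big)\in K.$$
Square brackets denote the coefficient of the indicated monomial. We regard $Q$ as a subfield of $\mathbf C((x))((t))$. Taking the coefficient of $x^{-1}$ term by term defines a map $[x^{-1}]:Q\to K$.

**2.3 Lemma.** *For every $h\in L$,*
$$\sum_{\mathfrak p}\operatorname{res}_{\mathfrak p}(h\,dx)=[x^{-1}]\operatorname{Tr}_{L/Q}h.$$

*Proof.* Residues commute with traces in finite extensions of Laurent series fields [Tat]. We may therefore assume that $L=Q$. By preparation and division,
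$$h=t^{-N}(b+r/W),$$
where $b\in P$, $W$ is a Weierstrass polynomial, and $r\in\mathbf C[[t]][x]$ has smaller degree than $W$. The term $b$ contributes to neither side.

By (3) and the residue theorem on the projective line over $K$, the residues of $(r/W)\,dx$ add up to the coefficient of $x^{-1}$ in the expansion of $r/W$ at $x=\infty$. Since $W$ is congruent to a power of $x$ modulo $t$, this expansion lies in $\mathbf C[x^{-1}][[t]]$. Thus it is also the expansion of $r/W$ in $\mathbf C((x))((t))$. ∎

## 3. Proof of theorem 1.3.

Let $t,x,y$ be linear forms on $\mathbf C^n$, and let $\gamma(s)$ be a branch at $0$ with $t\circ\gamma\ne0$. Write $\tilde\gamma=(t\circ\gamma,\,x\circ\gamma,\,y\circ\gamma)$. For an integer $p\ge3$ define an alternating bilinear form on $\mathcal D$ by
$$\Omega_p(\gamma)(D,D')=[s^{-1}]\ \frac{\det\big(d\tilde\gamma/ds,\ D\tilde\gamma,\ D'\tilde\gamma\big)}{(t\circ\gamma)^p}.\tag{4}$$
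Here $D$ and $D'$ act on the Taylor coefficients of $\tilde\gamma$.

**3.1 Proposition.** *Let $S\subset(\mathbf C^n,0)$, $n\ge3$, be an irreducible surface germ of multiplicity $a$. Let $g\in\mathcal O_n$ be such that $S\cap\{g=0\}$ is a curve, with branches $\gamma_1,\dots,\gamma_r$. Then there are linearly independent linear forms $t,x,y$ with rational coefficients, and positive integers $n_1,\dots,n_r$, such that $t\circ\gamma_i\ne0$ for all $i$ and*
$$\operatorname{rank}\sum_{i=1}^r n_i\,\Omega_p(\gamma_i)\le2p(p-2)\,a\qquad(p\ge3).$$

*Proof.* Let $B$ be the completed local ring of $S$. It is a two dimensional domain of multiplicity $a$. Let $L$ be its field of fractions. The nonmaximal primes of $B$ containing $g$ are the kernels of the maps $\gamma_i^*:B\to\mathbf C[[s]]$, and $\gamma_i^*$ identifies the residue field of the $i$-th prime with $\mathbf C((s))$.

*Step 1: the coordinates.* Choose two linear forms whose common zero set meets the tangent cone of $S$ only at $0$. This is a nonempty Zariski open condition, so we can take them with rational coefficients. They generate a reduction of the maximal ideal of $B$. Thus $B$ is finite of rank $a$ over the power series ring $P$ in these two forms, and every element of the maximal ideal of $B$ is integral over the ideal which they generate.

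Choose a primitive element of $L$ over $Q=\operatorname{Frac}P$ in the maximal ideal of $B$. Its minimal polynomial $\Phi$ is a Weierstrass polynomial over $P$. Let $\delta\in P$ be the discriminant of $\Phi$, and let $N(g)\in P$ be the norm of $g$. Both are nonzero.

Choose a rational basis $t,x$ for the span of the two forms such that $t$ does not divide the initial form of $\delta N(g)$. Then $P=\mathbf C[[t,x]]$, and
$$\text{after substituting } t=xv,\text{ both }\delta\text{ and }N(g)\text{ are powers of }x\text{ times units of }\mathbf C[[x,v]].\tag{5}$$
Since $N(g)$ vanishes on the projection of each branch and is not divisible by $t$, we have $t\circ\gamma_i\ne0$. Let $y$ be any rational linear form independent of $t$ and $x$.

Given $D,D'\in\mathcal D$, let them act coefficientwise on $P$, and extend them to derivations of $L$. They annihilate $t$ and $x$, but in general not $y$. We shall apply lemma 2.3 to
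$$h=\frac{Dg\cdot D'y-D'g\cdot Dy}{g}\in L.$$
Note that the ring $A$ of that lemma is the integral closure of $B[1/t]$.

*Step 2: the residues.* Fix a maximal ideal $\mathfrak p$ of $A$, with completed field $\kappa((\pi))$, and write $\partial=\partial/\partial\pi$. We have $\partial x\ne0$ because $x$ is transcendental over $K$. Extend $D$ from $K$ to $\kappa$, and let $D_0$ be its coefficientwise action on $\kappa((\pi))$. We claim that
$$D=D_0-\frac{D_0x}{\partial x}\,\partial\quad\text{on }L.\tag{6}$$
The two sides agree on $K$ and annihilate $x$, so they agree on $K[x]$. Both are $\mathfrak p$-adically continuous on $P[1/t]$, in which $K[x]$ is dense by (3). Hence they agree on $Q$, and then on its algebraic extension $L$. The same formula holds for $D'$ and $D_0'$.

By (6) and row operations,
$$h\,\partial x=\det\begin{pmatrix}\partial x&\partial g/g&\partial y\\0&Dg/g&Dy\\0&D'g/g&D'y\end{pmatrix}
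=\det\begin{pmatrix}\partial x&\partial g/g&\partial y\\D_0x&D_0g/g&D_0y\\D_0'x&D_0'g/g&D_0'y\end{pmatrix}.$$
Write $g$ as $\pi^\nu$ times a unit, with $\nu\ge0$. The derivations $D_0,D_0'$ preserve $\kappa[[\pi]]$ and annihilate $\pi$. So the only entry of the last matrix which can have a pole is $\partial g/g$, and its polar part is $\nu/\pi$. It follows that
$$\operatorname{res}_{\mathfrak p}(h\,dx)=-\nu\,\operatorname{Tr}_{\kappa/K}\big(D\bar x\,D'\bar y-D'\bar x\,D\bar y\big),\tag{7}$$
where $\bar x,\bar y\in\kappa$ are the residue classes of $x,y$.

We have $\nu>0$ exactly when $\mathfrak p$ lies over one of the branches. There is at least one such $\mathfrak p$ over each branch, since $t\circ\gamma_i\ne0$. Let $K_i$ be the field $\mathbf C((s))$, regarded as a finite extension of $K$ through $t\mapsto t\circ\gamma_i$. Put
$$n_i=\sum_{\mathfrak p\text{ over }\gamma_i}\nu_{\mathfrak p}\,[\kappa_{\mathfrak p}:K_i]>0.$$
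These integers do not depend on $D,D'$. Let $\beta_i\in K_i$ be the element $D\bar x\,D'\bar y-D'\bar x\,D\bar y$, where $\bar x=x\circ\gamma_i$, $\bar y=y\circ\gamma_i$, and $D,D'$ are extended from $K$ to $K_i$. Lemma 2.3 and (7) give
$$\sum_i n_i\operatorname{Tr}_{K_i/K}\beta_i=-[x^{-1}]\operatorname{Tr}_{L/Q}h.\tag{8}$$

As in (6), the extensions of $D,D'$ to $K_i$ differ from their coefficientwise actions on $\mathbf C((s))$ by multiples of $d/ds$. The extensions annihilate $t$. Therefore $\beta_i\,dt/ds$ equals the determinant in (4). Since residues commute with traces,
$$[t^{p-1}]\operatorname{Tr}_{K_i/K}\beta_i=[s^{-1}]\,\frac{\beta_i\,dt/ds}{t^p}=\Omega_p(\gamma_i)(D,D').$$
Thus (8) yields
$$\sum_i n_i\,\Omega_p(\gamma_i)(D,D')=-[x^{-1}t^{p-1}]\operatorname{Tr}_{L/Q}h.\tag{9}$$

*Step 3: the rank of the right hand side.* Substitute $t=xv$. By (5) and theorem 2.2, the polynomial $\Phi$ splits over $\mathbf C[[x^{1/E},v]]$ for some $E$. This gives $a$ embeddings $\iota$ of $L$ over $Q$ into the fraction field of that ring, and
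$$\operatorname{Tr}_{L/Q}h=\sum_\iota\iota(h).$$
The ring is integrally closed, so it contains each $\iota(B)$.

The group of $E$-th roots of unity acts on $x^{1/E}$ and permutes the embeddings. Consider an orbit with $e$ elements, and choose $\iota$ in it. The ring $\iota(B)$ is fixed pointwise by the subgroup of index $e$. Hence
$$\iota(B)\subset\mathbf C[[u,v]],\qquad u=x^{1/e}.$$
The product of all conjugates of $g$ is $N(g)$. By (5) we get $\iota(g)=u^b\epsilon$, where $b\ge0$ and $\epsilon$ is a unit of $\mathbf C[[u,v]]$. Since $y$ is integral over the ideal $(t,x)B$, the element $w=\iota(y)/x$ is integral over $\mathbf C[[u,v]]$, and so belongs to this ring.

The coefficientwise action of $D$ on $\mathbf C[[u,v]]$ extends its action on $P$. By uniqueness of extensions it commutes with $\iota$, and likewise for $D'$. Therefore
$$\iota(h)=x\Big(\frac{D\epsilon}{\epsilon}\,D'w-\frac{D'\epsilon}{\epsilon}\,Dw\Big).$$
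Now $x^{-1}t^{p-1}=x^{p-2}v^{p-1}$, and all embeddings in the orbit give the same coefficient of this monomial. The contribution of the orbit to the right hand side of (9) is thus
$$-e\,\big[u^{e(p-3)}v^{p-1}\big]\Big(\frac{D\epsilon}{\epsilon}\,D'w-\frac{D'\epsilon}{\epsilon}\,Dw\Big).\tag{10}$$

Both $D\epsilon/\epsilon$ and $Dw$ are power series in $u,v$ whose coefficients are linear functions of $D\in\mathcal D$. The monomial $u^{e(p-3)}v^{p-1}$ has
$$p\,(e(p-3)+1)\le p(p-2)\,e$$
ordered factorizations into two monomials. So (10) is a sum of at most $p(p-2)e$ forms of the type
$$\lambda(D)\mu(D')-\lambda(D')\mu(D)$$
with $\lambda,\mu$ linear, and each of these has rank at most two. The sizes $e$ of the orbits add up to $a$. This proves the proposition. ∎

*Proof of theorem 1.3 (a).* We work in the coordinates of definition 1. Applying three independent rational linear forms to the vectors $c_j$ gives numbers which are again algebraically independent over $\mathbf Q$.

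Let $\Gamma$ be a generic $k$-fold point, and let $S'$ be an irreducible component of $S$. Then $S'\cap\{g=0\}$ consists of some of the branches of $\Gamma$, say $\gamma_1,\dots,\gamma_r$. Apply proposition 3.1 to $S'$ with $p=3$, and put
$$\xi_i=x(c_i)/t(c_i),\qquad \eta_i=y(c_i)/t(c_i).$$
Only the leading coefficient of $\gamma_i$ contributes to (4), and we find
$$\Omega_3(\gamma_i)(D,D')=D\xi_i\,D'\eta_i-D'\xi_i\,D\eta_i.$$
The $2r$ numbers $\xi_i,\eta_i$ are algebraically independent. Hence $\sum n_i\Omega_3(\gamma_i)$ has rank $2r$, and $r\le3\operatorname{mult}_0S'$. Every branch of $\Gamma$ lies on some component of $S$. Summing over the components gives $k\le3\operatorname{mult}_0S$.

Now let $\Gamma$ be a generic cusp $\gamma$ of order $k$. Apply proposition 3.1 with $p=4$ to a component $S'$ of $S$ containing $\Gamma$. The numbers $t(c_j),x(c_j),y(c_j)$ for $k\le j\le2k$ are algebraically independent. For $k\le\alpha\le2k$ choose $D_\alpha\in\mathcal D$ which takes the value one on $x(c_\alpha)$ and annihilates the other numbers in this list. Choose $D'_\alpha$ in the same way for $y(c_\alpha)$. Then
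$$D_\alpha\tilde\gamma=(0,s^\alpha,0)+O(s^{2k+1}),\qquad D'_\beta\tilde\gamma=(0,0,s^\beta)+O(s^{2k+1}).$$

The error terms contribute to the determinant in (4) only in order at least
$$(k-1)+k+(2k+1)=4k.$$
Since $\tau=t\circ\gamma$ has order $k$, they do not affect the residue. Consequently $\Omega_4(\gamma)$ vanishes on the pairs $(D_\alpha,D_\beta)$ and $(D'_\alpha,D'_\beta)$, while
$$\Omega_4(\gamma)(D_\alpha,D'_\beta)=[s^{-1}]\,\frac{s^{\alpha+\beta}\,\tau'(s)}{\tau(s)^4}.$$
This is zero for $\alpha+\beta>3k$, and it equals $k/t(c_k)^3\ne0$ for $\alpha+\beta=3k$. The resulting matrix of size $k+1$ is therefore invertible, and $\Omega_4(\gamma)$ has rank at least $2k+2$. Proposition 3.1 gives $2k+2\le16\operatorname{mult}_0S'$. Hence $\operatorname{mult}_0S\ge k/8$. ∎

*Proof of theorem 1.3 (b).* In both cases $\Gamma$ has multiplicity $k$. By (2), the restriction of $F$ to a generic hyperplane $\{\ell=0\}$ has an isolated zero of multiplicity at most $mk$.

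Apply theorem 2.1 to this restriction, with $d=n-1$. After an invertible linear change of the components of $F$, there is a linear form $\ell'$ with
$$\dim\mathcal O_n/(F_1,\dots,F_{n-2},\ell,\ell')\le(mk)^{(n-2)/(n-1)}.$$
The germ $S=\{F_1=\dots=F_{n-2}=0\}$ has pure dimension two, and its multiplicity is at most the left hand side. Since $\Gamma=S\cap\{F_{n-1}=0\}$, part (a) gives
$$k/C\le(mk)^{(n-2)/(n-1)}.$$
Raising this to the power $n-1$ proves (b). ∎

*Proof of corollary 1.4.* Let $\varphi_0,\dots,\varphi_3$ be the four polynomials, and let $\tau_1,\dots,\tau_k$ be the roots of $\varphi_3$. They are distinct. The cone over $Z\cap\{z_3=0\}$ is the union of the lines in $\mathbf C^3$ spanned by the vectors
$$c_i=(\varphi_0(\tau_i),\varphi_1(\tau_i),\varphi_2(\tau_i)).$$
The coefficients of $\varphi_0,\varphi_1,\varphi_2$ are algebraically independent over $\mathbf Q(\tau_1,\dots,\tau_k)$. By Vandermonde's determinant, the $3k$ coordinates of the $c_i$ are independent linear forms in these coefficients. So the cone is a generic $k$-fold point.

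If two forms define $Z$, their restrictions to $\{z_3=0\}$ define this cone, and neither restriction vanishes identically. Apply theorem 1.3 (a), taking for $S$ the zero set of either restriction. ∎

## 4. Proof of theorems 1.1 and 1.2.

Let $Y$ be an irreducible curve in a complex manifold of dimension $n\ge3$ which supports a local complete intersection. The regular part of $Y$ is connected, so the local generators of the ideal have the same multiplicity $m$ along all local branches. Theorem 1.3 (b) gives $k\le8^{n-1}m^{n-2}$ at each generic $k$-fold point or generic cusp of order $k$. We have proved:

$(*)$ *An irreducible curve which has generic $k$-fold points, or generic cusps of order $k$, for arbitrarily large $k$ supports no local complete intersection.*

It remains to construct such curves.

**4.1 Lemma.** *Let $n\ge3$ and let $T\subset\mathbf C^n$ be dense. For each $j\ge1$ let an integer $N_j\ge1$ and finitely many holomorphic germs $\gamma_{j,i}:(\mathbf C,0)\to(\mathbf C^n,0)$ be given. Then there are a proper holomorphic map $f:\mathbf C\to\mathbf C^n$, distinct points $q_j\in T$, and a closed discrete set $\Lambda$ of distinct points $\zeta_{j,i}\in\mathbf C$ such that*

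*(i) $f(\zeta_{j,i}+s)=q_j+\gamma_{j,i}(s)+O(s^{N_j+1})$;*

*(ii) $f'\ne0$ outside $\Lambda$;*

*(iii) if $\zeta\ne\zeta'$ and $f(\zeta)=f(\zeta')$, then $\zeta=\zeta_{j,i}$ and $\zeta'=\zeta_{j,i'}$ for some $j,i,i'$.*

*Proof.* We first construct the pair $\phi=(f_1,f_2)$ as a limit of polynomial maps $\phi_j$. We use the maximum norm on $\mathbf C^2$. Put $\varepsilon_j=2^{-j-2}$ and $\phi_0(\zeta)=(\zeta,\zeta)$. We require that $\phi_j(0)=0$, that $\phi_j$ have the jets prescribed by (i) for the indices up to $j$, and that
$$|\phi_j-\phi_{j-1}|<\varepsilon_j\ \text{ on }\{|\zeta|\le j\},\qquad
|\phi_j|\ge\min(|\phi_{j-1}|,j)-\varepsilon_j\ \text{ on }\mathbf C.\tag{11}$$
The first estimate ensures that both components of every $\phi_j$ are nonconstant.

Suppose that $\phi_{j-1}=(u,v)$ has been found. Take a closed disc $\Delta$ containing $\{|\zeta|\le j\}$, the set $\{|u|\le j\}$, and all previous interpolation points. Choose distinct points $\zeta_{j,i}$ outside $\Delta$. Put $R=j+1+\max_\Delta|v|$, and choose $q_j\in T$ whose second coordinate has modulus greater than $R$. This coordinate differs from those of the previous points.

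By Runge's theorem with interpolation there is a polynomial $\tilde v$ with $|\tilde v-v|<\varepsilon_j$ on $\Delta$ which satisfies all the old and new interpolation conditions. The compact set $\Delta'=\{|\tilde v|\le R\}$ is polynomially convex. It contains $\Delta$ and none of the new points $\zeta_{j,i}$. Hence there is also a polynomial $\tilde u$ with $|\tilde u-u|<\varepsilon_j$ on $\Delta'$ which satisfies all the interpolation conditions.

Put $\phi_j=(\tilde u,\tilde v)$. On $\Delta$ this map is $\varepsilon_j$-close to $\phi_{j-1}$. On $\Delta'\setminus\Delta$ we have $|\tilde u|>j-\varepsilon_j$. Outside $\Delta'$ we have $|\tilde v|>j$. This proves (11).

The limit $\phi$ is entire, has the prescribed jets, and satisfies
$$|\phi|\ge\min(|\phi_{j-1}|,j)-1/4\qquad(j\ge1).$$
Since each $\phi_{j-1}$ is proper, so is $\phi$. The case $j=1$ shows that the zeros of $\phi$ lie in $\{|\zeta|\le1/4\}$. On the closed unit disc we have $|f_1(\zeta)-\zeta|\le1/4$. Rouché's theorem now gives $\phi^{-1}(0)=\{0\}$ and $\phi'(0)\ne0$.

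Consider the analytic set
$$V=\{(\zeta,\zeta')\in\mathbf C^2:\phi(\zeta)=\phi(\zeta')\}.$$
Its first projection is proper and has finite fibers. Each one dimensional component of $V$ therefore projects onto $\mathbf C$, and so contains $(0,0)$. Near that point $V$ is the diagonal. It follows that $\phi$ identifies only countably many pairs of distinct points. It also has only countably many critical points.

Let $\mathcal E$ be the closed affine subspace of $\mathcal O(\mathbf C)$ consisting of the functions with the jets required of $f_3$. It is nonempty, since $\Lambda$ is closed and discrete. We impose the following conditions on $f_3\in\mathcal E$:

- $f_3(\zeta)\ne f_3(\zeta')$ for each pair of distinct points, not both in $\Lambda$, which is identified by $\phi$;
- $f_3'(\zeta)\ne0$ for each critical point $\zeta\notin\Lambda$ of $\phi$.

Each condition removes a proper closed affine hyperplane from $\mathcal E$. By Baire's theorem they can all be satisfied at once. Choose $f_4,\dots,f_n$ with the required jets. Then $f$ is proper and satisfies (i) and (ii). It also satisfies (iii), because the points $q_j$ are distinct. ∎

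*Proof of theorem 1.1.* First let $X=\mathbf C^n$. For each $j$ take one germ
$$\gamma_j(s)=c_ks^k+\dots+c_{2k}s^{2k},\qquad k=j+1,$$
whose coefficients have algebraically independent coordinates, and put $N_j=2k$. The map $f$ given by lemma 4.1 is proper and injective. Its image $Y_0$ is an irreducible curve with a generic cusp of order $j+1$ at $q_j$. The assertion follows from $(*)$.

For a general $X$ we use Bishop's theorem [Bis] that there is an *almost proper* holomorphic map $\rho:X\to\mathbf C^n$. This means that all connected components of the preimage of a compact set are compact. As $X$ is Stein, the fibers of $\rho$ are discrete. If an open ball meets $\rho(X)$, then each component of its preimage is relatively compact, and hence maps properly onto the ball. So $\rho$ is surjective.

By Sard's theorem the set $T$ of regular values of $\rho$ is dense. Construct $f$ and $Y_0$ as above with $q_j\in T$. Let $Y$ be the irreducible component of $\rho^{-1}(Y_0)$ through some point over $q_1$. It is a curve. Let $\nu:M\to Y$ be its normalization.

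The map $\psi=f^{-1}\circ\rho\circ\nu:M\to\mathbf C$ is continuous, nonconstant, and holomorphic outside a discrete set. Hence it is holomorphic. Since $\rho$ is almost proper and $\nu$ is proper, every component of the preimage of a disc under $\psi$ is relatively compact. As before, it follows that $\psi$ is surjective.

Thus $Y$ contains a point over each $q_j$. At such a point $\rho$ is locally biholomorphic. The germ of $\rho^{-1}(Y_0)$ there is irreducible, so it coincides with the germ of $Y$. Therefore $Y$ has generic cusps of all orders $k\ge2$, and $(*)$ applies. ∎

For theorem 1.2 we also need local equations.

**4.2 Lemma.** *Let $k\ge n\ge2$, and suppose that any $n$ of the vectors $c_1,\dots,c_k\in\mathbf C^n$ are linearly independent. Then the union of the lines $\mathbf Cc_i$ is the zero set of $n-1$ homogeneous polynomials, with the same multiplicity along every line. For $n=3$ this multiplicity can be taken to be $(k-1)(k-2)$.*

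*Proof.* For $n=2$ take a product of linear forms. For $n\ge3$ choose linear coordinates $(z',w)$ in which $c_k=(0,1)$, and write $c_i=(c_i',b_i)$ for $i<k$. By induction, the lines $\mathbf Cc_i'\subset\mathbf C^{n-1}$ are defined by $n-2$ forms in $z'$ with a common multiplicity $m'$. In $\mathbf C^n$ the same forms define the union of the planes
$$\Pi_i=\{(sc_i',w):s,w\in\mathbf C\},\qquad i<k.$$

Put $r=k-2$ and $N=(k-1)r$. The $k-1$ vectors $c_i'$ are pairwise nonproportional, so forms of any degree at least $r$ take arbitrary values on them. For $0\le l\le N$ choose a form $H_l$ of degree $r+l$ with $H_l(c_i')=(-b_i)^l$ for all $i<k$. The form
$$G(z',w)=\sum_{l=0}^N\binom Nl w^{N-l}H_l(z')$$
restricts to $s^r(w-b_is)^N$ on $\Pi_i$. Adding the equation $G=0$ therefore cuts out exactly the $k$ lines. The multiplicity is $m'N$ along $\mathbf Cc_i$ for $i<k$, and $m'(k-1)r=m'N$ along $\mathbf Cc_k$. ∎

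*Proof of theorem 1.2.* For each $j$ put $k=n+j$ and $N_j=k$. Take $k$ germs $\gamma_{j,i}(s)=c_is$, where the coordinates of $c_1,\dots,c_k$ are algebraically independent. Lemma 4.1 gives a proper immersion $f$. Its image $Y$ is irreducible, is smooth outside the points $q_j$, and has a generic $(n+j)$-fold point at $q_j$. Thus (c) follows from $(*)$.

To prove (a), translate $q_j$ to the origin. The branches of $Y$ there have the form
$$c_is+s^{k-1}\theta_i(s),\qquad \theta_i(0)=0.$$
Choose forms $Q_i$ of degree $k-1$ with $Q_i(c_l)=\delta_{il}$, and linear forms $\lambda_i$ with $\lambda_i(c_i)=1$. The germ
$$\Psi(z)=z+\sum_{i=1}^kQ_i(z)\,\theta_i(\lambda_i(z))$$
is tangent to the identity, and it maps the line $\mathbf Cc_i$ onto the $i$-th branch. Hence lemma 4.2 provides $n-1$ local equations for $Y$ at $q_j$. They even have the same multiplicity along all branches at that point.

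To prove (b), put $U=\mathbf C^n\setminus Y$. For any abelian coefficient group $G$ and any $q\ge1$, Alexander duality gives
$$H^q(U;G)\cong H^{BM}_{2n-q-1}(Y;G),$$
where the right hand side is Borel–Moore homology. As $Y$ is connected and noncompact, these groups vanish for $q\ge2n-1$.

The fundamental class of $Y$ corresponds to a class in $H^{2n-3}(U;\mathbf Z)$ which has value one on the linking spheres. The obstructions to inducing this class by a map $\sigma:U\to S^{2n-3}$ lie in the groups
$$H^{q+1}(U;\pi_q(S^{2n-3})),\qquad q\ge2n-2,$$
and these are all zero. So $\sigma$ exists. The map $z\mapsto\operatorname{dist}(z,Y)\,\sigma(z)\in\mathbf C^{n-1}$, extended by zero on $Y$, satisfies (b). This argument applies to every irreducible curve in $\mathbf C^n$, $n\ge3$. ∎
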